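\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\oa}{\mathfrak{a}}
\newcommand{\oc}{\mathfrak{c}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}
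\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optimal normality of noisy eigenvectors in total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a deterministic symmetric $N\times N$ matrix whose spectrum is regular near some energy, and add to it $\sqrt t$ times a GOE matrix. We prove that any $q$ components of each of $p$ eigenvectors near that energy are within total variation distance $N^\varepsilon pq/(Nt)$ of independent Gaussian vectors with explicit covariances. Nothing is assumed about the eigenvectors of $H$, and $p$ and $q$ may grow with $N$. A matching lower bound shows that the rate and the threshold $pq\approx Nt$ are optimal up to the factor $N^\varepsilon$. For generalized Wigner matrices with smooth entries, it follows that a $p\times q$ block of bulk eigenvector entries is asymptotically Gaussian whenever $pq\le N^{1-\varepsilon}$, which is the exponent known for Haar matrices. The proof uses no eigenvector dynamics. It rests on the fact that, given the span of almost $Nt$ consecutive eigenvectors, their law is a weak tilt of Haar measure.
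\end{abstract}

\tableofcontents

\section{Introduction}

We consider the eigenvectors of $X=H+\sqrt t\,Z$, where $H$ is a deterministic real symmetric $N\times N$ matrix, $Z$ is drawn from the Gaussian orthogonal ensemble (GOE), and $t$ is small. We ask how many eigenvector entries can be replaced by Gaussian variables at once, and at what cost. In the bulk of the spectrum we answer both questions up to a factor $N^\varepsilon$.

When $H=0$ the eigenvector matrix is Haar distributed and the answer is known. After work of Diaconis and Freedman \cite{DF} and Jiang \cite{J}, it was shown by Jiang and Ma \cite{JM} and Stewart \cite{S} that a $p\times q$ block, multiplied by $\sqrt N$, approaches a Gaussian matrix in total variation when $pq=o(N)$. This condition is necessary \cite{JM}.

Beyond invariant ensembles, Gaussianity of eigenvector entries was first obtained by Knowles and Yin \cite{KY} and Tao and Vu \cite{TV}, under moment matching conditions. Bourgade and Yau \cite{BY} removed these conditions by means of the eigenvector moment flow. That method was extended to deterministic $H$ in \cite{BHY,Ben}. Marcinek and Yau \cite{MY} then treated several components of several eigenvectors jointly. Their main theorem assumes that the spectrum of $H$ is regular and that the test directions are delocalized in the eigenbasis of $H$. It states that each fixed mixed moment is within $N^{-\mathfrak d}$ of its Gaussian value, where $\mathfrak d>0$ is small and decreases with the order of the moment.

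The strongest quantitative result that we know of is due to Benigni and Lopatto \cite{BL}. It concerns generalized Wigner matrices with smooth entries and holds throughout the spectrum. For a block formed by $p$ eigenvectors and $q$ coordinates, it bounds the Kolmogorov distance to a Gaussian matrix by $N^\varepsilon pq^2/\sqrt N$. This allows $N^{1/2-\varepsilon}$ entries of a row, $N^{1/4-\varepsilon}$ entries of a column, or a square block of side $N^{1/6-\varepsilon}$. As pointed out in \cite{BL}, the corresponding Haar exponents are $1$, $1$ and $1/2$. In a different direction, Osman \cite{O} used integral formulas to obtain Gaussian tail asymptotics for finitely many entries at fixed energy.

Our main theorem keeps only the spectral hypothesis of \cite{MY}. It bounds the total variation distance between $q$ components of each of $p$ eigenvectors and their Gaussian counterparts by
\begin{equation}\label{eq:intro}
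N^\varepsilon\,\frac{pq}{Nt}.
\end{equation}
For every admissible $H$ and all $p\ge2$ and $q\ge1$, this is sharp up to $N^\varepsilon$. It gives the theorem of \cite{MY} with error $N^\varepsilon/(Nt)$ for moments of every order. For the matrices of \cite{BL} it gives all three Haar exponents in the bulk, and in total variation. We do not remove the factor $N^\varepsilon$, and we do not treat the spectral edges.

Let us describe the argument. Given the eigenvalues $\Lambda$, the eigenvector matrix $U$ has density proportional to $\exp(\frac N{2t}\Tr HU\Lambda U^\top)$ with respect to Haar measure. Condition also on the span of $n=N\eta$ consecutive eigenvectors, where $\eta$ is slightly smaller than $t$. What remains random is a matrix $O\in O(n)$ with density proportional to
\begin{equation}\label{eq:introtilt}
\exp\Big(\frac n2\Tr AOBO^\top\Big).
\end{equation}
Here $B$ contains the rescaled eigenvalues, and $tA$ is essentially the compression of $H$ to the span, minus a scalar. The proof has three steps.

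First, we show that $\|A\|\le C\sqrt{\eta/t}$. The tilt \eqref{eq:introtilt} is then weak compared with the curvature of $O(n)$, although $n$ is almost as large as $Nt$. Second, we prove the Haar estimate $pq/n$, up to $n^\varepsilon$, for every weak tilt. Conditioning on some columns produces another weak tilt, so the columns can be revealed one at a time. Third, we remove the conditioning. The conditional covariance has entries which fluctuate by about $n^{-1/2}$, and replacing it by its mean would naively cost $(pq^2/n)^{1/2}$. However, it is close to the conditional expectation of a Lipschitz function of $X$. An entropy inequality then shows that the true cost is again of order \eqref{eq:intro}.

Several ingredients are borrowed. The expansion in Lemma \ref{lem:poly} is a finite order version of the Schwinger--Dyson analysis of Collins, Guionnet and Maurel-Segala \cite{CGM}. The entropy chain rule was used for Wishart matrices by Bubeck and Ganguly \cite{BG}. Gaussian approximate eigenvectors, which enter Proposition \ref{prop:tilt}, are familiar from work of Backhausz and Szegedy \cite{BS}. As in \cite{BL}, we pass to Wigner matrices by the reverse heat flow of \cite{EPRSY}. The class of matrices in question is the following one from \cite{BL}.

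\begin{definition}[Smooth generalized Wigner matrices]\label{def:wigner}
A real symmetric random matrix $(w_{ab})$ is a \emph{generalized Wigner matrix} if its entries are centered and independent up to symmetry, $\sum_a\EE w_{ab}^2=1$ for all $b$, $C^{-1}\le N\EE w_{ab}^2\le C$, and $\EE|\sqrt Nw_{ab}|^k\le C_k$ for all $k$. It is \emph{smooth} if each $\sqrt Nw_{ab}$ has a density $e^{-v_{ab}}$ with $|v_{ab}^{(k)}(x)|\le C_k(1+|x|)^{C_k}$ for all $k$.
\end{definition}

\subsection{Outline of the paper}

Section \ref{sec:model} contains the model and the results. Section \ref{sec:fc} derives what we need from the local law, including the bound on $A$. Section \ref{sec:tilt} studies the measures \eqref{eq:introtilt} and is independent of the rest. Section \ref{sec:mix} treats Gaussian vectors with random covariance. Section \ref{sec:proof} proves the upper bound, the lower bound and the application to Wigner matrices.

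\section{Model and main theorem}\label{sec:model}

\subsection{Model}

Fix constants $\oa>1$, $\oc>0$ and $0<\kappa<1$. Let $E_0\in\RR$ be an energy and let $N^{-1}\le\eta_*\le r\le1$ be scales, all of which may depend on $N$. Write $m_H(z)=N^{-1}\Tr(H-z)^{-1}$. Our only hypothesis on $H$ is \cite[Assumption 2.1]{MY}.

\begin{assumption}\label{ass}
We have $\|H\|\le N^\oa$, and $\oa^{-1}\le\Im m_H(E+\ii y)\le\oa$ whenever $|E-E_0|\le r$ and $\eta_*\le y\le1$.
\end{assumption}

The matrix $Z$ is symmetric with independent centered Gaussian entries of variance $(1+\delta_{ab})/N$. We set
\begin{equation}\label{eq:time}
X=H+\sqrt t\,Z,\qquad N^\oc\eta_*\le t\le N^{-\oc}r .
\end{equation}
The eigenvalues of $X$ are $\lambda_1<\dots<\lambda_N$. The unit eigenvectors $u_1,\dots,u_N$ are given independent uniform signs.

\subsection{Preliminary notation}

The Stieltjes transform $m$ of the free convolution and the subordination function $\omega$ are defined by
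\[
m(z)=m_H(\omega(z)),\qquad \omega(z)=z+tm(z).
\]
Both extend continuously to the real line \cite{Biane}. Let $\rho=\pi^{-1}\Im m$ be the density, and let $\gamma_i$ be its quantile of order $(i-\frac12)/N$. Put
\[
\cI^\kappa=\{E:|E-E_0|\le(1-\kappa)r\},\qquad \cJ^\kappa=\{i:\gamma_i\in\cI^\kappa\}.
\]
For $E$ in this window the covariance matrix of \cite{MY} is
\begin{equation}\label{eq:R}
R(E)=\frac{\Im(H-\omega(E))^{-1}}{\Im m(E)}=t\,|H-\omega(E)|^{-2},\qquad R_i=R(\gamma_i).
\end{equation}
We let $h_i\sim\cN(0,R_i)$ be independent Gaussian vectors in $\RR^N$.

The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $\KL$ is relative entropy. The letter $D$ denotes an arbitrarily large constant. An event has \emph{overwhelming probability} if its complement has probability at most $N^{-D}$ for every $D$ and all large $N$. We write $a\prec b$, or $a=O_\prec(b)$, if for every $\xi>0$ we have $|a|\le N^\xi b$ with overwhelming probability. For matrices, error terms refer to the operator norm.

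\subsection{Statement of main results}

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} and \eqref{eq:time} hold, and let $\varepsilon>0$. Let $I\subset\cJ^\kappa$ have $p$ elements, and for $i\in I$ let $V_i$ be any deterministic real $N\times q$ matrix. Then
\begin{equation}\label{eq:main}
\dtv\Big(\big(\sqrt N\,V_i^\top u_i\big)_{i\in I},\ \big(V_i^\top h_i\big)_{i\in I}\Big)\le N^\varepsilon\,\frac{pq}{Nt}
\end{equation}
for all $N\ge N_0(\varepsilon,\oa,\oc,\kappa)$.
\end{theorem}

\begin{corollary}\label{cor:moments}
Under the same hypotheses, fix $k\ge1$. Uniformly in $i_1,\dots,i_k\in\cJ^\kappa$ and $v_1,\dots,v_k\in\RR^N$,
\[
\Big|\EE\prod_{a=1}^k\ip{\sqrt Nu_{i_a},v_a}-\EE\prod_{a=1}^k\ip{h_{i_a},v_a}\Big|\prec\frac1{Nt}\prod_{a=1}^k\ip{v_a,R_{i_a}v_a}^{1/2}.
\]
\end{corollary}

\begin{remark}
The delocalization hypothesis \cite[Assumption 2.2]{MY} implies $\ip{v,R_iv}\prec1$ for the test vectors allowed there. Hence Corollary \ref{cor:moments} contains \cite[Theorem 2.5]{MY}, with $N^\varepsilon/(Nt)$ in place of $N^{-\mathfrak d}$.
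\end{remark}

The bound \eqref{eq:main} cannot be improved by any power of $N$.

\begin{theorem}\label{thm:lower}
Suppose that Assumption \ref{ass} and \eqref{eq:time} hold, and let $\varepsilon>0$. For all large $N$, all $2\le p\le|\cJ^\kappa|$ and all $1\le q\le N$, one can choose $I$ and a common matrix $V_i=V$ so that the left side of \eqref{eq:main} is at least
\[
N^{-\varepsilon}\min\Big(1,\frac{pq}{Nt}\Big).
\]
\end{theorem}

Our application to Wigner matrices reads as follows.

\begin{theorem}\label{thm:wigner}
Let $u_1,\dots,u_N$ be the ordered eigenvectors, with independent uniform signs, of a smooth generalized Wigner matrix. Let $I\subset[\kappa N,(1-\kappa)N]$ have $p$ elements, and let each $V_i$ be a deterministic $N\times q$ matrix with orthonormal columns. For every $\varepsilon>0$ and all large $N$,
\[
\dtv\Big(\big(\sqrt N\,V_i^\top u_i\big)_{i\in I},\ \cN(0,\Id_{pq})\Big)\le N^\varepsilon\sqrt{\frac{pq}N}.
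\]
Suppose in addition that the law of the matrix is invariant under permutations of the coordinates, and that the columns of the $V_i$ are coordinate vectors. Then the bound improves to $N^\varepsilon pq/N$.
\end{theorem}

\begin{remark}
For fixed $p,q$ and general directions, the exponent $1/2$ cannot be improved in general \cite{BL}.
\end{remark}

\section{Free convolution and local law consequences}\label{sec:fc}

Write $G(z)=(X-z)^{-1}$ and $m_X=N^{-1}\Tr G$. We use the following known estimates from \cite[Section 7.1]{LY} and \cite[Proposition 2.2]{BHY}. They are collected in \cite[Propositions 3.1, 3.4 and 3.7]{MY}, and they involve only the eigenvalues of $H$.

\begin{proposition}[Regularity and rigidity]\label{prop:input}
Suppose that Assumption \ref{ass} and \eqref{eq:time} hold. For $z=E+\ii y$ with $E\in\cI^{\kappa/2}$ and $0\le y\le t$,
\begin{equation}\label{eq:reg}
C^{-1}\le\Im m(z)\le C,\qquad |m(z)|\le C\log N,\qquad |m'(z)|\le C/t.
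\end{equation}
For each $\xi>0$, with overwhelming probability,
\begin{equation}\label{eq:rigid}
|m_X(z)-m(z)|\le\frac{N^\xi}{Ny},\qquad |\lambda_j-\gamma_j|\le\frac{N^\xi}N
\end{equation}
for all such $z$ with $y\ge N^{\xi-1}$ and all $j\in\cJ^{\kappa/2}$.
\end{proposition}

In this region $\gamma_{j+1}-\gamma_j\asymp1/N$, $\Im\omega\asymp t$ and $|\omega'|\le C$. Also $|m_H^{(l)}(\omega)|\le l!\,\Im m_H(\omega)/(\Im\omega)^l\le C_lt^{-l}$ for $l\ge1$. Differentiating $\omega-tm_H(\omega)=z$ repeatedly therefore gives $|\omega^{(l)}|\le C_lt^{1-l}$. For $i\in\cJ^\kappa$ and $|z-\gamma_i|,|E-\gamma_i|\le t$ we deduce the following inequalities between functions of $H$:
\begin{equation}\label{eq:Rsmooth}
t\,|H-\omega(z)|^{-2}\asymp R_i,\qquad |\partial_E^lR(E)|\le C_lt^{-l}R_i .
\end{equation}
The density of $X$ is proportional to $\exp(-\frac N{4t}\|X-H\|_F^2)$. Gaussian concentration thus gives
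\begin{equation}\label{eq:conc}
\Var f(X)\le\frac{2t}N\EE\|\nabla f\|_F^2,\qquad \EE e^{f(X)-\EE f(X)}\le\exp\Big(\frac tN\sup\|\nabla f\|_F^2\Big).
\end{equation}

\begin{convention}\label{conv}
Fix a constant $0<\delta\le\oc/10$ and set
\[
n=\lfloor N^{1-\delta}t\rfloor,\qquad\eta=n/N .
\]
We assume that $pq\le N^{1-4\delta}t$ and that $V_i^\top R_iV_i=\Id_q$. In particular $\|V_i\|\le N^C$. Partition $\{1,\dots,N\}$ into consecutive blocks $J$ of length $n$, the last one possibly shorter. Only blocks which meet $\cJ^\kappa$ will be used. They have length $n$ and lie in $\cJ^{\kappa/2}$. For such a block put
\[
P_J=\sum_{j\in J}u_ju_j^\top,\qquad E_J=\gamma_{\min J},\qquad z_J=E_J+\ii\eta .
\]
When \eqref{eq:rigid} holds with $\xi=\delta$, we have $|\lambda_j-E_J|\le C_0\eta$ for all $j\in J$, where $C_0$ is a constant.
\end{convention}

The first consequence is that the \emph{expected} resolvent is known to relative precision $1/(Ny)$.

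\begin{lemma}\label{lem:mean}
If $i\in I$, $|z-\gamma_i|\le t$ and $y=\Im z\ge N^{-\delta}\eta$, then
\[
\big\|V_i^\top\big(\EE G(z)-(H-\omega(z))^{-1}\big)V_i\big\|\prec\frac1{Ny}.
\]
\end{lemma}

\begin{proof}
Work in an eigenbasis of $H$. The law of $X$ is invariant under conjugation by diagonal sign matrices, so $\EE G$ is diagonal. Put $g_a=(H_{aa}-\omega(z))^{-1}$. Gaussian integration by parts gives
\[
g_a^{-1}\EE G_{aa}=1+t\,\EE\big[(m_X-m)G_{aa}\big]+\frac tN\EE(G^2)_{aa}.
\]
Both $|(G^2)_{aa}|$ and $\|\nabla G_{aa}\|_F$ are at most $\Im G_{aa}/y$. Since $t/(Ny^2)\to0$, the first inequality of \eqref{eq:conc} gives $\EE|G_{aa}|\le2|\EE G_{aa}|$. By \eqref{eq:rigid},
\[
|\EE G_{aa}-g_a|\prec\frac{t|g_a|}{Ny}|\EE G_{aa}|+N^{-D}.
\]
As $t|g_a|\le C$, it follows that $|\EE G_{aa}|\le2|g_a|$. The right side is therefore $O_\prec((R_i)_{aa}/(Ny))$ by \eqref{eq:Rsmooth}. Now use $V_i^\top R_iV_i=\Id$.
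\end{proof}

\begin{lemma}\label{lem:norm}
If $i\in I\cap J$, then with overwhelming probability $\eta\|G(z_J)V_i\|^2\le C$ and $\|P_JV_i\|^2\le C\eta$.
\end{lemma}

\begin{proof}
Let $v=V_ix$ with $|x|=1$. By Lemma \ref{lem:mean} and \eqref{eq:Rsmooth}, we have $\eta\EE|G(z_J)v|^2=\ip{v,\Im\EE G(z_J)v}\le C$. The function $\log|G(z_J)v|$ is $\eta^{-1}$-Lipschitz in $X$. By \eqref{eq:conc}, the event $\eta|G(z_J)v|^2>e^2C$ has probability at most $\exp(-N\eta^2/4t)$. Since $N\eta^2/t\ge N^\delta q$, we may take a union bound over a $\frac12$-net of the unit sphere of $\RR^q$ with $5^q$ points. This proves the first bound. The second follows from $\|P_J(X-z_J)\|\le C\eta$.
\end{proof}

The next estimate is what makes the tilt weak.

\begin{proposition}[Compression of $H$]\label{prop:tilt}
Let $c_J=E_J+2t\Re m(z_J)$. With overwhelming probability,
\[
\|P_J(H-c_J)P_J\|\le C\sqrt{t\eta}.
\]
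\end{proposition}

\begin{proof}
Write $z=z_J$ and $Q(x)=\ip{x,(X-H+2t\Re m(z))x}$. Let $\Omega$ be the event that \eqref{eq:rigid} holds with $\xi=\delta$. On $\Omega$ we have $\|P_J(X-E_J)\|\le C_0\eta$. It is therefore enough to bound $Q$ on unit vectors in the range of $P_J$.

Given $X$, sample a Gaussian vector $x\in\RR^N$ with density
\[
(2\pi)^{-N/2}|\det(X-z)|\exp\big(-\tfrac12|(X-z)x|^2\big),
\]
and set $e=x/|x|$. For real $s$ put $X'=X+see^\top$. Then $(X'-z-s)x=(X-z)x$, and for fixed $x$ the map $X\mapsto X'$ is a translation. The joint density of the matrix and the vector, with $z+s$ in place of $z$, has total mass one. Substituting $X'$ into that integral gives the identity
\begin{equation}\label{eq:shift}
\EE\left[\exp\Big(-\frac{Ns}{2t}\ip{e,(X-H)e}-\frac{Ns^2}{4t}\Big)\frac{|\det(X'-z-s)|}{|\det(X-z)|}\right]=1 .
\end{equation}
Take $s=\pm\sqrt{t\eta}$, so that $Ns^2/t=n$. The rank one determinant formula gives $|\det(X-z-s)|\le(1+|s|/\eta)|\det(X'-z-s)|$. On $\Omega$, by \eqref{eq:reg} and \eqref{eq:rigid},
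\[
\log\frac{|\det(X-z-s)|}{|\det(X-z)|}=-N\int_0^s\Re m_X(z+u)\,du=-Ns\Re m(z)+O(n).
\]
Inserting these two facts into \eqref{eq:shift}, for both signs of $s$, we obtain
\begin{equation}\label{eq:expmoment}
\EE\left[\mathbf 1_\Omega\exp\Big(\frac{n|Q(e)|}{2\sqrt{t\eta}}\Big)\right]\le e^{Cn}.
\end{equation}

Now fix $X\in\Omega$ for which some unit vector $x_*$ in the range of $P_J$ has $|Q(x_*)|\ge L\sqrt{t\eta}$, and put $v=\sqrt{N/\eta}\,x_*$. We have $\EE[|x|^2\,|\,X]=N\Im m_X(z)/\eta\le C|v|^2$. Hence $|x|^2\le2C|v|^2$ with conditional probability at least $1/2$. On this event the identity
\[
Q(x+v)+Q(x-v)-2Q(x)=2Q(v)
\]
shows that one of $x$, $x+v$, $x-v$ lies in the set
\[
\mathcal B=\big\{w:|Q(w/|w|)|\ge cL\sqrt{t\eta}\big\}.
\]
So one of these three vectors lies in $\mathcal B$ with conditional probability at least $1/6$. By the Cameron--Martin formula and Cauchy--Schwarz,
\[
\PP(x\pm v\in\mathcal B\,|\,X)\le\PP(x\in\mathcal B\,|\,X)^{1/2}\exp\big(\tfrac12|(X-z)v|^2\big),
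\]
and $|(X-z)v|^2\le Cn$. Thus $\PP(x\in\mathcal B\,|\,X)\ge e^{-Cn}$, where $c$ and $C$ do not depend on $L$. By \eqref{eq:expmoment}, the set of such $X$ has probability at most $e^{(C-cL/2)n}$. Choose $L$ to be a large constant.
\end{proof}

Lastly, we construct smooth observables which will stand in for the conditional covariances. Fix an integer $M\ge2/\delta$. For $i\in I\cap J$ there is a deterministic smooth function $\phi_i$, supported between the quantiles $\gamma_j$ at one third and at two thirds of the block $J$, such that
\begin{equation}\label{eq:kernel}
|\phi_i^{(l)}|\le C_l\eta^{-1-l},\qquad \int\phi_i(E)f(E)\rho(E)\,dE=f(\gamma_i)
\end{equation}
for all $l\ge0$ and all polynomials $f$ of degree at most $M$. Indeed, take a nonnegative bump function on that interval and multiply it by $\eta^{-1}$ times a polynomial of degree $M$ in $(E-E_J)/\eta$. The conditions on the coefficients form a linear system. Its matrix is a Gram matrix of monomials, which has a bounded inverse because $\rho\asymp1$. The function $\phi_i$ need not be positive.

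\begin{lemma}\label{lem:Sigma}
Let $\Sigma_i=V_i^\top\phi_i(X)V_i$. Then $\|\EE\Sigma_i-\Id\|\prec1/n$. Moreover, $\Sigma_i$ agrees with overwhelming probability with a symmetric matrix $\widetilde\Sigma_i(X)$ which is $C/\eta$-Lipschitz in $X$ for the Frobenius norms, and $\EE\|\widetilde\Sigma_i-\Sigma_i\|\le N^{-D}$.
\end{lemma}

\begin{proof}
We use the Helffer--Sj\"ostrand formula $\phi_i(X)=\pi^{-1}\int\bar\partial\widetilde\phi(z)G(z)\,d^2z$. For any fixed $k$, the extension $\widetilde\phi$ can be chosen to be supported in $|z-E_J|\le C\eta$, with
\[
|\bar\partial\widetilde\phi(z)|\le C_k\eta^{-2}(|\Im z|/\eta)^k .
\]
If $k$ is large, the region $|\Im z|<N^{-\delta}\eta$ contributes at most $N^{-D}$. On the rest we apply Lemma \ref{lem:mean}. Since $\pi^{-1}\Im(H-\omega(E))^{-1}=\rho(E)R(E)$, we get
\[
\EE\Sigma_i=\int\phi_i(E)\rho(E)\,V_i^\top R(E)V_i\,dE+O_\prec(1/n).
\]
Expand $R(E)$ to order $M$ around $\gamma_i$. By \eqref{eq:Rsmooth} and \eqref{eq:kernel}, the integral equals $\Id+O((\eta/t)^{M+1})$, and $(\eta/t)^{M+1}\le1/n$.

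On the set of matrices with $\eta\|G(z_J)V_i\|^2\le C$, we have $\|G(z)V_i\|\le C\sqrt\eta/|\Im z|$ on the support of $\widetilde\phi$. For two matrices $X,X'$ in this set, the resolvent identity therefore gives
\[
\|\Sigma_i(X)-\Sigma_i(X')\|_F\le C\|X-X'\|_F\int\frac{\eta\,|\bar\partial\widetilde\phi(z)|}{|\Im z|^2}\,d^2z\le\frac C\eta\|X-X'\|_F .
\]
Let $\widetilde\Sigma_i$ be a Kirszbraun extension of $\Sigma_i$ from this set. The remaining claims follow from Lemma \ref{lem:norm} and polynomial bounds on the moments of both matrices.
\end{proof}

\section{Weak tilts of Haar measure}\label{sec:tilt}

In this section $n$ is the only large parameter, and $\prec$ refers to $n$. Fix $\theta\in(0,1)$ and put $\alpha=n^{-\theta}$. Constants may depend on $\theta$ and $D$. We write $\tr=n^{-1}\Tr$.

\begin{definition}\label{def:tilt}
Let $A$ be a symmetric $n\times n$ matrix with $\|A\|\le\alpha$, and let $B=\operatorname{diag}(b_1,\dots,b_n)$ with $|b_j|\le1$. The \emph{weak tilt} $\mu_{A,B}$ is the probability measure on $O(n)$ with density proportional to $\exp(\frac n2\Tr AOBO^\top)$ with respect to Haar measure. The columns of $O$ are denoted by $o_1,\dots,o_n$.
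\end{definition}

The measure is invariant under changing the sign of any column. It is also stable under conditioning. Fix $k\le n/2$ columns, let $P$ be the projection onto their orthogonal complement, and put $n'=n-k$. On the range of $P$, the other columns then have law
\begin{equation}\label{eq:stable}
\mu_{A',B'},\qquad A'=\frac n{n'}PAP,
\end{equation}
where $B'$ consists of the remaining $b_j$. This is a weak tilt with $\theta/2$ in place of $\theta$.

\subsection{Concentration and covariance}

\begin{lemma}\label{lem:lsi}
Under $\mu_{A,B}$, functions of at most $n-1$ columns satisfy the logarithmic Sobolev inequality $\operatorname{Ent}(f^2)\le\frac Cn\EE\|\nabla f\|_F^2$. In particular they satisfy the Poincar\'e inequality with constant $C/n$, and a $1$-Lipschitz function is subgaussian with variance at most $C/n$.
\end{lemma}

\begin{proof}
By changing the sign of an unused column we may condition on $SO(n)$. In the Frobenius metric this group has Ricci curvature $(n-2)/4$. Along $Oe^{s\Xi}$, the second derivative of the exponent is $\frac n2\Tr(O^\top AO[\Xi,[\Xi,B]])$, which is at most $2\alpha n\|\Xi\|_F^2$ in absolute value. The Bakry--\'Emery criterion \cite[Section 4.4]{AGZ} applies.
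\end{proof}

We call a polynomial \emph{bounded} if its degree, its number of variables and its coefficients are bounded independently of $n$.

\begin{lemma}[Polynomial covariance]\label{lem:poly}
For every $D$ there is a constant $M$ such that, for all $i$,
\begin{equation}\label{eq:poly}
n\,\EE[o_io_i^\top]=\sum_{k,l=0}^Mc_{kl}\,b_i^l\,A^k+O(n^{-D}).
\end{equation}
Each $c_{kl}$ is a bounded polynomial in the traces $\tr A^j$ and $\tr B^j$ whose coefficients depend only on $n$. Moreover, $n\EE[o_io_i^\top]=\Id+O(\alpha)$.
\end{lemma}

\begin{proof}
Let $F$ be symmetric with $\|F\|\le1$. Call $A$ and $F$ \emph{fixed} letters, and call $\widetilde B=OBO^\top$ and $o_io_i^\top$ \emph{rotating} letters. A monomial is a product of normalized traces of nonempty words. A word is \emph{mixed} if it contains letters of both kinds.

Consider a monomial $\tr(w)T$ in which $w=w_1\cdots w_k$ is mixed. By cyclicity we may assume that $w_1$ is rotating and $w_k$ is fixed. For antisymmetric $\Xi$, let $\partial_\Xi$ be the derivative along $O\mapsto e^{s\Xi}O$. It sends a rotating letter $w_j$ to $[\Xi,w_j]$. Invariance of Haar measure gives
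\[
\EE\Big[\partial_\Xi\big(\Tr(\Xi w)\,T\big)+\frac n2\Tr(\Xi w)\Tr(\Xi[\widetilde B,A])\,T\Big]=0 .
\]
Sum over $\Xi=e_ae_b^\top-e_be_a^\top$ with $a<b$, divide by $n^2$, and use
\begin{align*}
\sum_\Xi\Tr(\Xi S\,\Xi S')&=\Tr(S^\top S')-\Tr S\,\Tr S',\\
\sum_\Xi\Tr(\Xi S)\Tr(\Xi S')&=\Tr(S^\top S')-\Tr(SS').
\end{align*}
The derivative of a rotating letter $w_j$ contributes
\[
\big(\tr(w_{\le j})\tr(w_{>j})-\tr(w_{<j})\tr(w_{\ge j})\big)T,
\]
together with monomials multiplied by $n^{-1}$. The only empty word that occurs here is $w_{<1}$, and it produces $-\tr(w)T$. The derivative of $T$ contributes monomials multiplied by $n^{-2}$. Hence $\EE[\tr(w)T]$ is a linear combination, with bounded coefficients, of expectations of three kinds of terms:
\begin{enumerate}
\item monomials with the same letters and one more trace;
\item monomials with the same letters, multiplied by $n^{-1}$ or $n^{-2}$;
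\item monomials with one more letter $A$ and one more letter $\widetilde B$.
\end{enumerate}

Start from $\tr(Fo_io_i^\top)$ and apply this rule repeatedly. Stop at a monomial if it has no mixed word, or if it was reached through $M+1$ steps of the second or third kind. The procedure ends after boundedly many steps, because a monomial has no more traces than letters. All letters have norm at most one and $n^{-1}\le\alpha$, so the terms stopped for the second reason add up to $O(\alpha^{M+1})$.

Each of $F$ and $o_io_i^\top$ occurs exactly once in every monomial. A monomial without mixed words is therefore a product of $\tr(FA^k)$, of $\tr(o_io_i^\top\widetilde B^l)=b_i^l/n$, and of normalized traces of powers of $A$ and $B$. Multiplying by $n^2$ and letting $F$ range over rank one projections proves \eqref{eq:poly}, with error $O(n^2\alpha^{M+1})$. For the last claim, compare \eqref{eq:poly} with the same formula for $A=0$. The terms containing $A$ are $O(\alpha)$, and for $A=0$ the left side is $\Id$.
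\end{proof}

\subsection{One column}

\begin{lemma}\label{lem:column}
Let $V$ be an $n\times q$ matrix of rank $q\le n^{1-\theta}$. Let $Y=\sqrt n\,V^\top o_i$, and let $\Gamma$ be its covariance. Then
\[
\KL\big(Y\,\|\,\cN(0,\Gamma)\big)\prec q^2/n^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $V$ has orthonormal columns. Write $o=o_i$ and $\widehat A=A/\alpha$. Call a random variable \emph{admissible} if it is a bounded polynomial in quadratic forms $\ip{o,Fo}$, where the matrices $F$ are deterministic and $\|F\|\le1$. Lemmas \ref{lem:lsi} and \ref{lem:poly} give
\begin{equation}\label{eq:quad}
\Var\ip{o,Fo}\le\frac{C\|F\|_F^2}{n^2},\qquad \EE\big(\ip{o,Fo}-\EE\ip{o,Fo}\big)^4\le\frac{C\|F\|^4}{n^2}.
\end{equation}

\emph{Step 1: the density of $o$.} Let $e^\Psi$ be the density of $o$ on the sphere, and let $P=\Id-oo^\top$. For $w\perp o$, differentiate along $O\mapsto e^{s\Xi}O$ with $\Xi=wo^\top-ow^\top$. This gives
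\[
\nabla\Psi(o)=n\Big(b_iP-\sum_{j\ne i}b_j\,\EE[o_jo_j^\top\,|\,o]\Big)Ao .
\]
In particular $|\nabla\Psi|\le2\alpha n$. Apply Lemma \ref{lem:poly} to the conditional law \eqref{eq:stable} and expand $P=\Id-oo^\top$ everywhere, including in the traces. Every resulting term contains at least one factor $A$, so
\begin{equation}\label{eq:chi}
\nabla\Psi(o)=n\chi o+O(n^{-D}),\qquad\chi=\alpha\sum_{l\le C}\chi_l\widehat A^l,
\end{equation}
where the scalars $\chi_l$ are admissible.

\emph{Step 2: admissible variables barely depend on few coordinates.} Let $\Pi$ be a deterministic orthogonal projection of rank at most $Cq$. Define the seminorm $\|f\|_*=\|\EE[f\,|\,\Pi o]-\EE f\|_{L^2}$. We claim that
\begin{equation}\label{eq:star}
\|f\|_*\le C\sqrt q/n\qquad\text{for admissible }f .
\end{equation}
Let $\Delta$ be the supremum of $\|\ip{o,Fo}\|_*$ over symmetric $F$ with $\|F\|\le1$. Expand $f$ to first order around the means of its arguments and use the second bound in \eqref{eq:quad}. This gives $\|f\|_*\le C(\Delta+1/n)$, so it suffices to bound $\Delta$.

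Put $Q=\Id-\Pi$ and $d=\operatorname{rank}Q\ge n/2$. Since $\|F-QFQ\|_F^2\le Cq$, by \eqref{eq:quad} we may assume that $F=QFQ$, at a cost $C\sqrt q/n$. Given $\Pi o$, the vector $Qo$ lies on a sphere. The vector field
\[
\zeta=|Qo|^2Fo-\ip{o,Fo}Qo
\]
is tangent to this sphere, and its divergence there is $|Qo|^2\Tr F-d\ip{o,Fo}$. Integration by parts and \eqref{eq:chi} give
\[
\frac dn\,\EE\big[\ip{o,Fo}\,\big|\,\Pi o\big]=|Qo|^2\tr F+\EE\big[\ip{\zeta,\chi o}\,\big|\,\Pi o\big]+O(n^{-D}).
\]
The first term on the right has standard deviation at most $C\sqrt q/n$, by \eqref{eq:quad} applied to $\Pi$. The variable $\ip{\zeta,\chi o}$ is $\alpha$ times an admissible one. Hence $\Delta\le C\sqrt q/n+C\alpha(\Delta+1/n)$. Since $\alpha\to0$, this proves \eqref{eq:star}.

\emph{Step 3: the score of $Y$.} Put $o_\perp=(\Id-VV^\top)o$ and $\sigma=|o_\perp|^2=1-|Y|^2/n$. For $w\in\RR^n$ consider the vector field
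\[
\zeta_w=w-\sigma^{-1}\ip{w,o}\,o_\perp .
\]
It is tangent to the unit sphere and satisfies $V^\top\zeta_w=V^\top w$. It is homogeneous of degree zero in $o$, so its spherical and Euclidean divergences agree. Both equal $-\sigma^{-1}(\ip{w,o_\perp}+(n-q-2)\ip{w,o})$. By \eqref{eq:chi},
\begin{equation}\label{eq:div}
\operatorname{div}\zeta_w+\ip{\zeta_w,\nabla\Psi}=-\frac1\sigma\Big(n\ip{w,\cH o}+\ip{w,o_\perp}+O(n^{-D}|w|)\Big),
\end{equation}
where
\[
\cH=\Big(\frac{n-q-2}n+\ip{o_\perp,\chi o}\Big)\Id-\sigma\chi .
\]
Thus $\cH=\sum_{l\le C}f_l\widehat A^l$ with admissible $f_l$, and $\cH=\Id+O(\alpha)$. Let $T=(\EE\cH)^{-1}$ and $S=V^\top TV$. Both are symmetric and equal to $\Id+O(\alpha)$.

Let $\nu$ be the density of $Y$. Integrate by parts against test functions of $Y$, using the fields $\zeta_w$ with $w$ running over the columns of $TV$. By \eqref{eq:div},
\begin{equation}\label{eq:score}
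-S\,\nabla\log\nu(Y)=\frac1\sigma\Big(Y+\EE\Big[\sqrt n\,V^\top T(\cH-\EE\cH)o+\frac{V^\top To_\perp}{\sqrt n}\,\Big|\,Y\Big]+O(n^{-D})\Big).
\end{equation}
Let $\Pi$ project onto the span of the columns of $V$ and of all the matrices $\widehat A^lTV$ that occur. Then $Y$ and the vectors $\sqrt n\,V^\top T\widehat A^lo$ are functions of $\Pi o$. Their norms are at most $2\sqrt n|\Pi o|$, which is $O_\prec(\sqrt q)$ by Lemmas \ref{lem:lsi} and \ref{lem:poly}. Conditioning first on $\Pi o$ and using \eqref{eq:star} for the $f_l$, we see that the first term in the conditional expectation contributes $O_\prec(q/n)$ in $L^2$. The second contributes at most $C\sqrt q/n$, by Lemma \ref{lem:poly}. Also $\|(\sigma-\EE\sigma)Y\|_{L^2}\prec q/n$, by \eqref{eq:quad}.

It remains to control the factor $1/\sigma$. The density of $o$ with respect to the uniform measure is at most $e^{2\pi\alpha n}$. Under the uniform measure $\sigma$ has the Beta law with parameters $(n-q)/2$ and $q/2$. Therefore $\EE[\sigma^{-2};\sigma<1/2]\le e^{-cn}$. With $\Gamma'=(\EE\sigma)S$, we conclude from \eqref{eq:score} that
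\[
\EE\big|\nabla\log\nu(Y)+(\Gamma')^{-1}Y\big|^2\prec q^2/n^2 .
\]
The density $\nu$ is smooth on the ball $|Y|^2<n$ and vanishes to high order at its boundary. The Gaussian logarithmic Sobolev inequality thus gives $\KL(Y\,\|\,\cN(0,\Gamma'))\prec q^2/n^2$. Among centered Gaussian laws, the relative entropy is smallest for the one with covariance $\Gamma$.
\end{proof}

\subsection{Many columns}

\begin{proposition}\label{prop:block}
Let $I\subset\{1,\dots,n\}$ have $p$ elements, and let the $V_i$ be $n\times q$ matrices, where $pq\le n^{1-\theta}$. Put $Y_i=\sqrt n\,V_i^\top o_i$, and let $\Gamma_i$ be its covariance under $\mu_{A,B}$. Then
\[
\dtv\Big((Y_i)_{i\in I},\ \bigotimes_{i\in I}\cN(0,\Gamma_i)\Big)\prec\frac{pq}n .
\]
\end{proposition}

\begin{proof}
Linear maps do not increase total variation, so we may assume that each $V_i$ has orthonormal columns. We may also assume that $I=\{1,\dots,p\}$. Fix $k\le p$ and write
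\[
V=V_k,\qquad W=(o_1,\dots,o_{k-1}),\qquad P=\Id-WW^\top,\qquad n'=n-k+1 .
\]
By Lemma \ref{lem:poly},
\begin{equation}\label{eq:WV}
\EE\|W^\top A^lV\|_F^2\le2pq/n\qquad(l\ge0).
\end{equation}
By Lemma \ref{lem:lsi}, the event $\Omega_k=\{\|W^\top V\|\le1/2\}$ therefore has probability at least $1-e^{-cn}$.

Let $\Gamma(W)$ be the covariance of $Y_k$ given $W$, so that $\EE\Gamma(W)=\Gamma_k$. By \eqref{eq:stable} and Lemma \ref{lem:poly}, both $\Gamma_k$ and, on $\Omega_k$, the matrix $\Gamma(W)$ lie between $\frac12\Id$ and $2\,\Id$. The conditional law $\nu_W$ of $Y_k$ is centered. Hence, on $\Omega_k$, Lemma \ref{lem:column} gives
\begin{align}
\KL\big(\nu_W\,\|\,\cN(0,\Gamma_k)\big)&=\KL\big(\nu_W\,\|\,\cN(0,\Gamma(W))\big)+\KL\big(\cN(0,\Gamma(W))\,\|\,\cN(0,\Gamma_k)\big)\notag\\
&\le O_\prec(q^2/n^2)+C\|\Gamma(W)-\Gamma_k\|_F^2 .\label{eq:step}
\end{align}

To estimate the last term, use Lemma \ref{lem:poly} once more:
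\[
\Gamma(W)=\sum_{j\le M}c_j(W)\,V^\top P(AP)^jV+O(n^{-D}).
\]
Here $c_j(W)$ is a bounded polynomial in the quantities $\Tr(PAP)^l/n'$. A variation $\dot W$ changes $P$ by $-\dot WW^\top-W\dot W^\top$. It follows that $\|\nabla c_j\|_F\le C\sqrt p/n$.

Let $v_a$ denote the columns of $V$. Every term in the derivative of $\ip{v_a,P(AP)^jv_b}$ contains a factor $W^\top(AP)^lv_a$ or $W^\top(AP)^lv_b$. Expanding $P$ shows that $|W^\top(AP)^lv|\le C\sum_{l'\le l}|W^\top A^{l'}v|$. Thus
\[
\big\|\nabla\ip{v_a,P(AP)^jv_b}\big\|_F\le C\sum_{l\le j}\big(|W^\top A^lv_a|+|W^\top A^lv_b|\big).
\]
Apply the Poincar\'e inequality to each entry of the polynomial expression, sum over $a$ and $b$, and use \eqref{eq:WV}. The result is
\begin{equation}\label{eq:var}
\EE\|\Gamma(W)-\Gamma_k\|_F^2\le\frac Cn\Big(q\cdot\frac{pq}n+q\cdot\frac p{n^2}\Big)+n^{-D}\le\frac{Cpq^2}{n^2}.
\end{equation}

Finally, let $Y_k'=Y_k$ on $\Omega_k$, and otherwise let $Y_k'$ be an independent sample from $\cN(0,\Gamma_k)$. Then $Y'=Y$ except with probability $pe^{-cn}$. By the chain rule and the convexity of relative entropy, together with \eqref{eq:step} and \eqref{eq:var},
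\[
\KL\Big(Y'\,\Big\|\bigotimes_k\cN(0,\Gamma_k)\Big)\le\sum_{k=1}^p\EE\big[\mathbf 1_{\Omega_k}\KL\big(\nu_W\,\|\,\cN(0,\Gamma_k)\big)\big]\prec\frac{p^2q^2}{n^2}.
\]
Pinsker's inequality completes the proof.
\end{proof}

\section{Gaussian vectors with random covariance}\label{sec:mix}

The following lemma shows that subgaussian fluctuations of the covariance affect the law of a Gaussian vector only at second order.

\begin{lemma}\label{lem:mix}
Let $p,q\le N$. Let $\cE=\bigoplus_{i=1}^p\cE_i$ be a random matrix with symmetric $q\times q$ blocks, not necessarily independent, such that
\begin{equation}\label{eq:subg}
\EE\exp(\Tr F\cE_i)\le\exp(L^2\|F\|_F^2)
\end{equation}
for all $i$ and all symmetric $F$. Suppose that $qL^2\le N^{-c}$ for a constant $c>0$. Let $\Gamma$ be a random covariance matrix such that $\|\Gamma-\Id-\cE\|\le\beta$ with overwhelming probability. If $g$ is an independent standard Gaussian vector in $\RR^{pq}$, then
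\[
\dtv(\Gamma^{1/2}g,g)\le C\big(pqL^2+\sqrt{pq}\,\beta\big)+N^{-D}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:subg} and H\"older's inequality, for every symmetric $pq\times pq$ matrix $F$,
\begin{equation}\label{eq:joint}
\EE\exp(\Tr F\cE)\le\exp(pL^2\|F\|_F^2),\qquad \EE\|\cE\|_F^2\le Cpq^2L^2 .
\end{equation}
A union bound over a net in each block shows that $\|\cE\|\le1/4$ with overwhelming probability. Let $\cE'=\cE$ on this event and $\cE'=0$ otherwise. Then $\EE\|\cE-\cE'\|_F\le N^{-D}$. We may assume that $\beta\le1/4$. Two centered Gaussian laws with covariances between $\frac12\Id$ and $\frac32\Id$ are at relative entropy at most $C$ times the squared Frobenius distance of the covariances. By Pinsker's inequality we may therefore replace $\Gamma$ by $\Id+\cE'$, at a cost $C\sqrt{pq}\,\beta+N^{-D}$.

Let $f$ be measurable with $|f|\le1$, and put $\widetilde f(x)=\EE f(x+g/2)$. Since $\nabla^2\widetilde f(x)=4\EE[(gg^\top-\Id)f(x+g/2)]$, we have $\|\nabla^2\widetilde f(x)\|_F\le C$ in every dimension. For $0\le s\le1$, let $x_s$ have conditional law $\cN(0,\frac34\Id+s\cE')$ given $\cE$. Then
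\begin{align*}
\EE f\big((\Id+\cE')^{1/2}g\big)-\EE f(g)&=\EE\widetilde f(x_1)-\EE\widetilde f(x_0)\\
&=\frac12\int_0^1\EE\Tr\big(\cE\,\nabla^2\widetilde f(x_s)\big)\,ds+O(N^{-D}).
\end{align*}
Let $\nu$ be the product of the law of $\cE$ and $\cN(0,\frac34\Id)$. The relative entropy of the law of $(\cE,x_s)$ with respect to $\nu$ is at most $C\EE\|\cE\|_F^2$. For real $\lambda$, the Donsker--Varadhan inequality and \eqref{eq:joint} give
\[
\lambda\,\EE\Tr\big(\cE\,\nabla^2\widetilde f(x_s)\big)\le Cpq^2L^2+\log\int e^{\lambda\Tr(\cE\nabla^2\widetilde f(x))}\,d\nu\le CpL^2(q^2+\lambda^2).
\]
Taking $\lambda=\pm q$ bounds the integrand by $CpqL^2$.
\end{proof}

\section{Proof of main results}\label{sec:proof}

\subsection{Asymptotic normality}\label{ssec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\delta=\min(\varepsilon/4,\oc/10)$. The claim is trivial unless $pq\le N^{1-4\delta}t$. After enlarging the range of $V_i$ to dimension $q$ and changing its basis, we may assume that $V_i^\top R_iV_i=\Id$. We are then in the setting of Convention \ref{conv}, and must compare $Y_i=\sqrt N\,V_i^\top u_i$ with independent standard Gaussian vectors.

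Let $\cG$ be the $\sigma$-field generated by the eigenvalues and all the projections $P_J$. Choose a $\cG$-measurable orthonormal frame $\bar U_J$ of the range of $P_J$, and write $(u_j)_{j\in J}=\bar U_JO_J$. Given the eigenvalues $\Lambda$, the matrix $U=(u_1,\dots,u_N)$ has density proportional to $\exp(\frac N{2t}\Tr HU\Lambda U^\top)$ with respect to Haar measure. The exponent is a sum over blocks. Given $\cG$, the matrices $O_J$ are therefore independent, and $O_J$ has the density in Definition \ref{def:tilt} with
\[
A=\frac{C_0}t\,\bar U_J^\top(H-c_J)\bar U_J,\qquad b_j=\frac{\lambda_j-E_J}{C_0\eta}\quad(j\in J).
\]
Here we used that subtracting a scalar from either matrix changes the exponent only by a constant.

Let $\Omega$ be the event that \eqref{eq:rigid} holds with $\xi=\delta$, that $\|P_JV_i\|^2\le C\eta$ for all $i\in I\cap J$, and that the bound of Proposition \ref{prop:tilt} holds, for all blocks meeting $I$. This event is $\cG$-measurable and has overwhelming probability. On it $|b_j|\le1$ and $\|A\|\le CN^{-\delta/2}\le n^{-\delta/3}$. Also $pq\le n^{1-\delta/3}$. Apply Proposition \ref{prop:block} in each block, with $\theta=\delta/3$, and add the errors. We find that
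\begin{equation}\label{eq:cond}
\dtv\Big(\operatorname{Law}(Y\,|\,\cG),\ \bigotimes_{i\in I}\cN(0,\Gamma_i)\Big)\prec\frac{pq}n,\qquad\Gamma_i=\EE[Y_iY_i^\top\,|\,\cG].
\end{equation}

Next we identify $\Gamma_i$. Fix $i\in I\cap J$. On $\Omega$ we have $\|\bar U_J^\top V_i\|^2\le Cn/N$. By Lemma \ref{lem:poly} there are $\cG$-measurable matrices $S_0,\dots,S_M$ of bounded norm such that
\begin{equation}\label{eq:polycov}
N\,\EE\big[V_i^\top u_ju_j^\top V_i\,\big|\,\cG\big]=\sum_{l=0}^Mb_j^lS_l+O(N^{-D})\qquad\text{for all }j\in J .
\end{equation}
Increase $M$ so that $M\ge2/\delta$, and construct $\phi_i$ with this $M$. On $\Omega$, the support of $\phi_i$ contains only eigenvalues with index in $J$. The function $\phi_i(E)((E-E_J)/C_0\eta)^l$ has derivative $O(\eta^{-2})$. Rigidity and \eqref{eq:kernel} therefore give
\[
\frac1N\sum_{j\in J}\phi_i(\lambda_j)\,b_j^l=\Big(\frac{\gamma_i-E_J}{C_0\eta}\Big)^l+O_\prec(1/n)=b_i^l+O_\prec(1/n).
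\]
Multiply \eqref{eq:polycov} by $\phi_i(\lambda_j)/N$ and sum over $j$. This yields $\EE[\Sigma_i\,|\,\cG]=\Gamma_i+O_\prec(1/n)$. By Lemma \ref{lem:Sigma},
\begin{equation}\label{eq:Gamma}
\Gamma_i=\Id+\cE_i+O_\prec(1/n),\qquad\cE_i=\EE[\widetilde\Sigma_i\,|\,\cG]-\EE\widetilde\Sigma_i .
\end{equation}
By Jensen's inequality and \eqref{eq:conc}, the matrices $\cE_i$ satisfy \eqref{eq:subg} with
\[
L^2=\frac{Ct}{N\eta^2}\le\frac{CN^{2\delta}}{Nt}.
\]
In particular $qL^2\le CN^{-2\delta}$. Averaging \eqref{eq:cond} over $\cG$ and applying Lemma \ref{lem:mix}, we obtain
\[
\dtv\big(Y,\cN(0,\Id_{pq})\big)\prec\frac{pq}n+pqL^2+\frac{\sqrt{pq}}n\le CN^{2\delta}\frac{pq}{Nt}.
\]
Since $2\delta<\varepsilon$, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
Normalize so that $\ip{v_a,R_{i_a}v_a}=1$. On the event $\Omega$ above, $\ip{\sqrt Nu_{i_a},v_a}$ is a conditionally centered $C\sqrt n$-Lipschitz function of one column of $O_J$. By Lemma \ref{lem:lsi} it is $O_\prec(1)$, and it is always at most $N^C$. We may thus truncate the monomial at height $N^\xi$, at a cost $N^{-D}$. Now apply Theorem \ref{thm:main} with $p,q\le k$.
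\end{proof}

\subsection{Optimality}

If the entries were independent, a smooth function of $X$ would fluctuate more than the Gaussian Poincar\'e inequality allows. This forces negative correlations between eigenvectors, which a quartic statistic detects.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Write $K=Nt$, take $\delta=\min(\varepsilon/5,\oc/10)$, and suppose first that $pq\le N^{-4\delta}K$. Put $E_1=\Re\omega(E_0)$, so that $|E_1-E_0|\le r$ by \eqref{eq:reg}. Let $\mathcal M$ be the number of eigenvalues of $H$ within distance $4\oa^2t$ of $E_1$. Assumption \ref{ass} gives
\[
\frac1\oa\le\Im m_H(E_1+\ii t)\le\frac{\mathcal M}K+\frac1{2\oa^2}\Im m_H(E_1+4\ii\oa^2t)\le\frac{\mathcal M}K+\frac1{2\oa}.
\]
Hence $\mathcal M\ge q$. Let the columns $e_1,\dots,e_q$ of $V$ be orthonormal eigenvectors of $H$ for such eigenvalues. Define
\[
x_{ai}=\sqrt K\ip{e_a,u_i},\qquad r_{ai}=t\ip{e_a,R_ie_a},\qquad\Theta_i^{ab}=x_{ai}x_{bi}-\delta_{ab}r_{ai}.
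\]
Under the Gaussian law in \eqref{eq:main}, the $x_{ai}$ are independent with variances $r_{ai}$. By \eqref{eq:R} we have $r_{ai}\asymp1$ when $|\gamma_i-E_0|=O(t)$.

Let $\ell\ge2$ be a constant. Put $\varphi(E)=(1-|E-E_0|/(\ell t))_+$ and $\varphi_i=\varphi(\gamma_i)$. The map $X\mapsto\varphi(X)$ is $(\ell t)^{-1}$-Lipschitz in Frobenius norm. By \eqref{eq:conc}, the variable $K\ip{e_a,\varphi(X)e_b}$ has variance at most $2K/\ell^2$. By rigidity, $\max_i|\varphi(\lambda_i)-\varphi_i|\prec1/K$, so this variable differs from $\sum_i\varphi_ix_{ai}x_{bi}$ by $O_\prec(1)$. Corollary \ref{cor:moments} gives $\EE\sum_i\varphi_i\Theta_i^{ab}=O_\prec(1)$. Therefore
\[
\EE\Big(\sum_i\varphi_i\Theta_i^{ab}\Big)^2\le\frac{3K}{\ell^2}.
\]
On the other hand, Corollary \ref{cor:moments} applied to the indices with $|\gamma_i-E_0|\le t$ gives $\sum_i\varphi_i^2\,\EE(\Theta_i^{ab})^2\ge c_0K$, with $c_0$ independent of $\ell$. Fixing $\ell$ large, we obtain for all $a,b$
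\[
\sum_{i\ne k}\varphi_i\varphi_k\,\EE\big[\Theta_i^{ab}\Theta_k^{ab}\big]\le-c_0K/2 .
\]
The number of indices with $\varphi_i>0$ is of order $K$. Averaging over their subsets of size $p$, we find a set $I$ such that
\begin{equation}\label{eq:S}
S=\sum_{i\ne k\in I}\varphi_i\varphi_k\sum_{a,b=1}^q\Theta_i^{ab}\Theta_k^{ab}\qquad\text{satisfies}\qquad\EE S\le-\frac{cp^2q^2}K .
\end{equation}
Under the Gaussian law $S$ has mean zero.

We claim that $S\prec pq$ under both laws. We use the following consequence of \cite[Theorem 1.2]{AW}. If a random vector satisfies a logarithmic Sobolev inequality with bounded constant, then every polynomial $S$ of degree four in it satisfies
\[
\|S\|_{L^k}\le C_k\sum_{j=0}^4\|\EE\nabla^jS\|_F .
\]
For our polynomial $\|\nabla^4S\|_F\le Cpq$. Under the Gaussian law the other terms vanish.

Under the true law, we condition on $\cG$ and work on $\Omega$, as in Section \ref{ssec:main}, with $V_i=V(V^\top R_iV)^{-1/2}$. The vector $(x_{ai})$ is a $C\sqrt n$-Lipschitz function of the $O_J$. By Lemma \ref{lem:lsi} and tensorization it satisfies the required inequality. By \eqref{eq:Gamma} and \eqref{eq:subg},
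\[
\EE[\Theta_i^{ab}\,|\,\cG]\prec N^\delta K^{-1/2}.
\]
Apply \eqref{eq:cond} to two eigenvectors and at most two directions, and truncate as in the proof of Corollary \ref{cor:moments}. This gives $\EE[\Theta_i^{ab}\Theta_k^{ab}\,|\,\cG]\prec N^{2\delta}/K$ for $i\ne k$. The term $j=0$ is thus $O_\prec(p^2q^2N^{2\delta}/K)=O_\prec(pq)$.

Sign symmetry of the individual eigenvectors removes the terms $j=1$ and $j=3$. It also removes all second derivatives except $\partial_{ai}\partial_{bi}S=4\varphi_i\sum_{k\ne i}\varphi_k\Theta_k^{ab}$. The term $j=2$ is therefore $O_\prec(\sqrt p\,q\cdot pN^\delta K^{-1/2})=O_\prec(pq)$. This proves the claim.

Now truncate $S$ at height $N^\xi pq$. By \eqref{eq:S}, the total variation distance $\mathsf d$ between the two laws satisfies $cp^2q^2/K\le2N^\xi pq\,\mathsf d+N^{-D}$. Hence $\mathsf d\ge N^{-\delta}pq/K$ for large $N$, with $\xi=\delta/2$.

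If $pq>N^{-4\delta}K$, choose $2\le p'\le p$ and $q'\le q$ so that $p'q'$ lies between $\frac14N^{-4\delta}K$ and $N^{-4\delta}K$. Apply the above to $p',q'$ and enlarge $I$ and $V$ arbitrarily. This cannot decrease the distance, which is then at least $cN^{-4\delta-\xi}\ge N^{-\varepsilon}$.
\end{proof}

\subsection{Comparison for Wigner matrices}

We use the local laws for generalized Wigner matrices \cite{EKYY,BEKYY}. Let $\Re z$ lie in a compact subset of $(-2,2)$, and let $N^{-1+\xi}\le\Im z\le C$. The normalized trace of the resolvent is then within $O_\prec((N\Im z)^{-1})$ of the semicircle Stieltjes transform. Its quadratic form at a deterministic unit vector is within $O_\prec((N\Im z)^{-1/2})$ of the same quantity. Bulk eigenvalues are within $O_\prec(1/N)$ of the semicircle quantiles.

\begin{proof}[Proof of Theorem \ref{thm:wigner}]
Let $\tau>0$ be small in terms of $\varepsilon$, and put $t=N^{-\tau}$. We may assume that $pq\le N^{1-20\tau}$.

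\emph{Step 1: reverse heat flow.} Let $\nu$ be the density of $\sqrt Nw_{ab}$, and put $s=(1+\delta_{ab})t$. Let $\vartheta$ be a smooth cutoff which equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Define
\[
\widetilde\nu(x)\propto\vartheta(N^{-\xi}x)\sum_{k<M}\frac{(-s/2)^k}{k!}\,\nu^{(2k)}(x).
\]
Choose first $M$ large and then $\xi\le\tau$ small. We have $|\nu^{(k)}|\le C_k(1+|x|)^{C_k}\nu$, so the sum lies between $\nu/2$ and $2\nu$ on the support of the cutoff. Thus $\widetilde\nu$ is a probability density. Taylor's formula for the heat semigroup and the moment bounds give
\[
\int(1+x^2)\big|\widetilde\nu*\cN(0,s)-\nu\big|\,dx\le N^{-D}.
\]
An affine change of size $O(N^{-D})$ makes the first two moments match exactly. Because of the Gaussian convolution, it costs at most $N^{1-D}$ in total variation.

We obtain a random matrix $H$, independent of $Z$, such that $X=H+\sqrt tZ$ is within total variation distance $N^{-2}$ of the given matrix. The entries of $H$ are independent and bounded by $CN^{\tau-1/2}$. Both $X$ and $H/\sigma$ are generalized Wigner matrices, where $\sigma^2=1-t(1+1/N)$. If the given matrix is permutation invariant, so is $H$.

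\emph{Step 2: conditioning on $H$.} With overwhelming probability, $H$ satisfies Assumption \ref{ass} on any fixed compact subinterval of $(-2,2)$, with $\eta_*=N^{-1/2}$. (To have $r\le1$, rescale by $1/2$, which does not affect eigenvectors.) The quantiles $\gamma_i$ are within $2\sqrt t$ of the eigenvalues of $H$, so the window can be chosen to cover $I$. Given such an $H$, Theorem \ref{thm:main} replaces the vectors $\sqrt NV_i^\top u_i$ by independent Gaussian vectors with covariances $V_i^\top R_iV_i$. The cost is $O_\prec(pq/(Nt))$.

Let $m_\sigma$ be the Stieltjes transform of the semicircle law of variance $\sigma^2$. Let $\gamma_i^\circ$ be the quantiles of the semicircle law of variance $\sigma^2+t=1-t/N$. Let $\omega_i^\circ$ be the solution of $\omega-tm_\sigma(\omega)=\gamma_i^\circ$ in the upper half plane, so that $\Im\omega_i^\circ\asymp t$. Comparing the rigidity of $X$ with \eqref{eq:rigid} gives $|\gamma_i-\gamma_i^\circ|\prec1/N$. By the local law for $H$,
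\[
\omega(\gamma_i)-tm_\sigma(\omega(\gamma_i))=\gamma_i^\circ+O_\prec(1/N).
\]
Since $m_\sigma'$ is bounded in the bulk, $|\omega(\gamma_i)-\omega_i^\circ|\prec1/N$. Hence $R_i=R_i^\circ+O_\prec(1/(Nt^2))$, where
\[
R_i^\circ=t|H-\omega_i^\circ|^{-2}=\frac{\Im(H-\omega_i^\circ)^{-1}}{\Im m_\sigma(\omega_i^\circ)}.
\]
The local laws also give
\begin{equation}\label{eq:wigmean}
\|\EE R_i^\circ-\Id\|\prec(Nt)^{-1/2},\qquad|N^{-1}\Tr\EE R_i^\circ-1|\prec(Nt)^{-1}.
\end{equation}

\emph{Step 3: averaging over $H$.} Put $G=(H-\omega_i^\circ)^{-1}$. For a symmetric $q\times q$ matrix $F$ let $f=\Tr(FV_i^\top R_i^\circ V_i)$ and $T=GV_iFV_i^\top G$. Then $\|T\|_F\le Ct^{-2}\|F\|_F$. By the second order resolvent expansion, changing the entry $H_{ab}$ by $s$ changes $f$ by at most
\[
C|s||T_{ab}|+Cs^2t^{-1}\big(|T_{aa}|+|T_{bb}|+|T_{ab}|\big).
\]
With $|s|\le CN^{\tau-1/2}$, the squares of these bounds add up to at most $v=CN^{10\tau-1}\|F\|_F^2$, for every $H$. A function of independent variables with this property satisfies $\EE e^{f-\EE f}\le e^{v/2}$; see \cite[Theorem 6.7]{BLM} and its proof. Thus $\cE_i=V_i^\top(R_i^\circ-\EE R_i^\circ)V_i$ satisfies \eqref{eq:subg} with $L^2=CN^{10\tau-1}$. By Lemma \ref{lem:mix}, the distance to be estimated is
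\begin{equation}\label{eq:wigfinal}
O_\prec\Big(N^{10\tau}\frac{pq}N+\sqrt{pq}\,\max_{i\in I}\big\|V_i^\top(\EE R_i^\circ)V_i-\Id\big\|\Big).
\end{equation}
Together with \eqref{eq:wigmean}, this proves the first bound.

In the permutation invariant case, $\EE R_i^\circ=a\,\Id+b\,\mathbf e\mathbf e^\top$, where $\mathbf e=N^{-1/2}(1,\dots,1)^\top$. By \eqref{eq:wigmean}, $|b|\prec(Nt)^{-1/2}$ and $|a-1|\prec(Nt)^{-1}$. For coordinate vectors $|V_i^\top\mathbf e|^2=q/N$. The second term in \eqref{eq:wigfinal} is then $O_\prec(pq/(Nt))$, which proves the second bound.
\end{proof}

\end{document}
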